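\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}

\newcommand{\CH}{\mathcal{H}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Tr}{\mathrm{Tr}\,}
\newcommand{\diag}{\mathrm{diag}}
\newcommand{\Det}{\mathrm{det}}
\renewcommand{\Re}{\mathrm{Re}\,}
\renewcommand{\Im}{\mathrm{Im}\,}
\newcommand{\ud}{\,\mathrm{d}}

\title[Transmission eigenvalues in absorbing media]{Existence and
density of transmission eigenvalues in absorbing media}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
We prove that the interior transmission problem has infinitely many
eigenvalues for every bounded, measurable and uniformly absorbing
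refractive index on any bounded open subset of $\R^d$. The
eigenvalues near the positive axis obey a Weyl law which involves
only the volume of the scatterer. We also allow the absorption to
vanish, and answer the existence question left open by Sylvester,
\cite{syl}, for all passive media in his class when $d\leq 4$, and
for the Born approximation in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $D\subset\R^d$ be a non-empty bounded open set and let
$n\in L^\infty(D)$ be a complex-valued refractive index, independent
of the frequency. A number $\lambda=k^2\neq0$ is a \emph{transmission
eigenvalue} if there are $w,w_0\in L^2(D)$, not both zero, such that
\begin{equation} \label{e1}
  \Delta w+\lambda nw=0,\qquad \Delta w_0+\lambda w_0=0,\qquad
  w-w_0\in H^2_0(D).
\end{equation}
This problem was introduced in \cite{kir} and \cite{como}, and it
has become a central object in inverse scattering, see \cite{cavo}.
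The medium is \emph{passive} if $\Im n\geq0$. We call it
\emph{uniformly absorbing} if $\Im n$ is bounded below by a positive
constant.

Problem \eqref{e1} is not self-adjoint, so the existence of even one
eigenvalue needs proof. Suppose that $n$ is real and that the
contrast $n-1$ has a fixed sign and is bounded away from zero. Then
the work of P\"aiv\"arinta and Sylvester \cite{pasy} and of Cakoni,
Gintides and Haddar \cite{cgh} yields infinitely many real
eigenvalues. For complex $n$ we meet two obstacles:
\begin{itemize}
\item[-] \emph{No variational principle:} absorption removes the
real eigenvalues, and these are the only ones that min-max arguments
detect;
\item[-] \emph{Too few resolvent bounds:} the classical theory of
Agmon \cite{agm} requires resolvent estimates along sufficiently many
rays, and the known proofs of these require continuous coefficients.
\end{itemize}

Cakoni, Colton and Haddar \cite{cch} studied a conductivity model of
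absorption. They found eigenvalues when the absorption is small or
the medium is spherically stratified. Sylvester \cite{syl} proved
that the spectrum of \eqref{e1} is discrete for complex
$n\in L^\infty(D)$, under a condition on the contrast near
$\partial D$. His theorem allows the spectrum to be empty, and his
paper ends with the problem of showing that the resolvent is not
quasi-nilpotent. Robbiano \cite{rob1,rob2} obtained existence,
completeness and a trace formula when $\partial D$ and $n$ are
$C^\infty$ and the values of $n$ lie in a sufficiently narrow sector,
of opening less than $\pi/2$; see also \cite{hkop}. Weyl laws are
known when the principal part of the index is real, for smooth data
\cite{rob2} and for continuous coefficients on $C^2$ domains
\cite{ngng}.

The purpose of this paper is to establish existence in absorbing
media without regularity assumptions. Our main result is the
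following: \emph{every uniformly absorbing medium has infinitely many
transmission eigenvalues, and for all small $\varepsilon>0$,}
\[
  \#\{\lambda:\ |\lambda|\leq t,\ |\arg\lambda|<\varepsilon\}
  \sim\omega|D|\,t^{d/2}\qquad \text{\emph{as} } t\to\infty .
\]
Here $\omega$ is $(2\pi)^{-d}$ times the volume of the unit ball.
Nothing is assumed about $\partial D$, the dimension, the real part
of $n$ or the size of the absorption. As far as we know, this formula
is new even for smooth media. A second result covers Sylvester's
class, apart from the media for which one explicit integral vanishes.
That integral never vanishes for his passive media when $d\leq4$.

The proofs need resolvent bounds along at most two rays. We compare a
regularized determinant of the problem with that of an explicit
model. The comparison is an inequality in general, and it is an
asymptotic equality wherever the resolvent is bounded. By the maximum
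principle, equality at one point spreads to a whole sector. The use
of determinants and subharmonic functions for counting eigenvalues
has a long history, see \cite{mar}, \cite{wid} and \cite{sjo}.
Deducing existence from trace asymptotics goes back to \cite{agm} and
\cite{agma}.

\medskip

Section~2 contains the statements, Theorems~\ref{t1} and \ref{t2}. In
Section~3 we apply them to concrete classes of media, and we show
that the usual Weyl formula for the total number of eigenvalues is
false in the presence of absorption. Section~4 collects two facts
about determinants. The theorems are proved in Section~5. Section~6
describes the case that we leave open.

\section{Existence and density: general results}

We write $L^2=L^2(D)$ and extend its elements by zero. The space
$H^2_0$ is the closure of $C_c^\infty(D)$ in $H^2(\R^d)$, and
$\CY:=\{v\in L^2:\Delta v\in L^2\}$, the Laplacian being taken in $D$
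in the sense of distributions. Thus $\Delta|H^2_0$ and $\Delta|\CY$
are closed operators, adjoint to each other. Arguments and powers are
principal values.

Let $m\in L^\infty(D)$, $\kappa\in\{0,1\}$ and $n:=1+\kappa m$.
Following \cite{syl}, we consider the pencil
\[
  P(\lambda):=\begin{pmatrix}-\Delta-\lambda n&-m\\
  0&-\Delta-\lambda\end{pmatrix}
\]
in $\CH:=L^2\oplus L^2$, with domain $H^2_0\oplus\CY$. If $\kappa=1$
and $\lambda\neq0$, the substitution $u=w-w_0$, $v=\lambda w_0$ turns
\eqref{e1} into $P(\lambda)(u,v)=0$. The case $\kappa=0$ is the Born
approximation. Our hypotheses are as follows.
\begin{itemize}
\item[(H1)] The closed convex hull $\CN$ of the essential range of
$n$ does not meet $(-\infty,0]$.
\item[(H2)] There is a compact set $D_0\subset D$ such that $1/m$ is
essentially bounded on $D\setminus D_0$, and the closed convex hull
of its essential range there does not meet $[-\kappa,0]$.
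\end{itemize}
A uniformly absorbing medium satisfies both, with $D_0=\varnothing$,
because
\begin{equation} \label{e2}
   \Im\frac{1}{n-1}=-\frac{\Im n}{|n-1|^2}\leq-c<0 .
\end{equation}

Put $M:=\diag(n,1)$ and $L:=M^{-1}P(0)$, so that
$P(\lambda)=M(L-\lambda)$. We shall see that the spectrum of $L$
consists of isolated eigenvalues of finite algebraic multiplicity. We
list the non-zero ones as $\lambda_j$, repeated according to this
multiplicity, and set $N(t):=\#\{j:|\lambda_j|\leq t\}$. Let
$\alpha_-$ and $\alpha_+$ be the minimum and the maximum of $\arg$ on
$\CN$. For a uniformly absorbing medium,
$0<\alpha_-\leq\alpha_+<\pi$.

\begin{theorem} \label{t1}
Let $\kappa=1$ and let $n$ be uniformly absorbing. Let
$0<\varepsilon<\alpha_-$. Then the following hold as $t\to\infty$.
\begin{itemize}
\item[a)] $\#\{j:|\lambda_j|\leq t,\ |\arg\lambda_j|<\varepsilon\}
=\omega|D|\,t^{d/2}+o(t^{d/2})$.
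\item[b)] All but $o(t^{d/2})$ of the other eigenvalues with
$|\lambda_j|\leq t$ satisfy
$-\alpha_+-\varepsilon<\arg\lambda_j<-\alpha_-+\varepsilon$.
\item[c)] If $\arg n$ is constant, then
\[
  N(t)=\omega\,t^{d/2}\int_D\big(1+|n|^{d/2}\big)\ud x+o(t^{d/2}).
\]
\end{itemize}
\end{theorem}

If the absorption may vanish, the two families of eigenvalues in
Theorem~\ref{t1} are no longer separated by a sector. The relevant
quantity is then the complex number
\[
   W:=\int_D\big(1+n(x)^{d/2}\big)\ud x .
\]

\begin{theorem} \label{t2}
Assume {\rm (H1)} and {\rm (H2)}. Then the spectrum of $L$ is
discrete and $N(t)=O(t^{d/2})$. Moreover the following hold.
\begin{itemize}
\item[a)] If $W\neq0$, then for every $\eta>0$,
\[
  \liminf_{t\to\infty}\frac{N((1+\eta)t)-N(t)}{t^{d/2}}>0 .
\]
\item[b)] As $t\to\infty$,
\[
  \sum_{|\lambda_j|\leq t}\lambda_j^{-d/2}
  =\frac d2\,\omega W\log t+o(\log t).
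\]
\item[c)] If $\kappa=0$, then $N(t)=2\omega|D|\,t^{d/2}+o(t^{d/2})$.
\end{itemize}
\end{theorem}

By b), $\limsup t^{-d/2}N(t)\geq\omega|W|$, and the spectrum
determines $W$. In the plane, for instance, it determines the total
absorption $\int_D\Im n$.

\section{Existence and density: examples}

\subsection{Sylvester's class}
The hypotheses of \cite[Theorem~1]{syl} are that $\kappa=1$,
$\Re n\geq\delta>0$ in $D$, and one of the following holds for some
$m_*>0$:
\begin{itemize}
\item[-] $\Re(e^{i\theta}m)>m_*$ near $\partial D$, for some
$|\theta|<\pi/2$;
\item[-] $m$ is real, and $m\leq-m_*$ near $\partial D$.
\end{itemize}
Clearly (H1) holds. In the first case $\Re(e^{-i\theta}/m)$ has a
positive lower bound near $\partial D$, whereas
$\Re(e^{-i\theta}s)\leq0$ for $s\in[-1,0]$. In the second case
$1/m\leq-1/(1-\delta)<-1$ near $\partial D$. So (H2) holds as well.
In \cite[Theorem~2]{syl}, $\kappa=0$ and the first condition is
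imposed with arbitrary $\theta$. This too implies (H1) and (H2).

\begin{corollary} \label{t3}
Assume {\rm (H1)} and {\rm (H2)}. In each of the following cases
$W\neq0$, so that $N(t)$ lies between two positive multiples of
$t^{d/2}$ for all large $t$:
\begin{itemize}
\item[a)] $\kappa=0$;
\item[b)] $d\leq2$ and $\Re n\geq0$;
\item[c)] $\Im n\geq0$ and $\alpha_+<2\pi/d$.
\end{itemize}
Case {\rm c)} includes all passive media with $\Re n\geq\delta>0$
when $d\leq4$.
\end{corollary}
\begin{proof}
In cases a) and b), $\Re W\geq|D|$. In case c) the argument of
$n^{d/2}$ lies in $[0,\pi)$. Hence either $\Im W>0$, or $n>0$ almost
everywhere and $W>0$. Finally, a bounded $n$ with $\Re n\geq\delta$
has $\alpha_+<\pi/2$.
\end{proof}

\subsection{Failure of the usual Weyl formula}
It is natural to expect that Theorem~\ref{t1}-c) holds without the
restriction on $\arg n$. This is not so, even for polynomial indices.
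The example uses rotation invariance in the manner of Seeley
\cite{see} and Christiansen \cite{chr}.

\begin{proposition} \label{t4}
Let $D$ be the unit ball of $\R^d$, $d\geq2$. Let $\Im\nu>0$ and
$n_a(x):=\nu+a(x_1+ix_2)$, where $|a|<\Im\nu$. The transmission
eigenvalues of $n_a$ and their multiplicities do not depend on $a$.
Consequently, for $a\neq0$,
\[
  \lim_{t\to\infty}\frac{N(t)}{t^{d/2}}
  =\omega|D|\big(1+|\nu|^{d/2}\big)
  <\omega\int_D\big(1+|n_a|^{d/2}\big)\ud x .
\]
\end{proposition}
\begin{proof}
The corresponding operators $L_a$ have discrete spectrum and form a
holomorphic family with common domain, \cite[Chapter~VII]{kat}. A
rotation in the $(x_1,x_2)$-plane shows that $L_a$ is unitarily
equivalent to $L_{e^{i\theta}a}$. Fix $a_0$ and a circle which avoids
the spectrum of $L_{a_0}$. The power sums of the eigenvalues inside
this circle are holomorphic in $a$ near $a_0$, and they depend only
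on $|a|$. They are therefore constant. So the multiplicity of any
given $\lambda$ is locally constant in $a$, and hence constant. The
limit is given by Theorem~\ref{t1}-c) for $a=0$. The inequality holds
because $|\zeta|^{d/2}$ is strictly subharmonic for $\zeta\neq0$.
\end{proof}

\section{Regularized determinants, the maximum principle}

Let $p\geq2$ be an integer. We denote the Schatten norm by
$\|\cdot\|_p$ and the operator norm by $\|\cdot\|$. If
$\|A\|_p<\infty$ and $a_j$ are the eigenvalues of $A$, then
\[
  \Det_p(1-A):=\prod_jE_p(a_j),\qquad
  E_p(w):=(1-w)\exp\sum_{k=1}^{p-1}\frac{w^k}{k}.
\]
This determinant is continuous with respect to $\|\cdot\|_p$, and
\begin{equation} \label{e3}
  \log|\Det_p(1-A)|\leq\gamma_p\|A\|_p^p,\qquad
  \sum_j|a_j|^p\leq\|A\|_p^p,
\end{equation}
see \cite[Chapters 1 and 9]{sim}. The next lemma does not require
$1-A$ to be invertible. It rests on the product formula for $\Det_p$,
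cf. \cite{bri}, whose short proof we include.

\begin{lemma} \label{t5}
Suppose that $\|A\|$, $\|B\|$ and $\|(1-B)^{-1}\|$ do not exceed $b$,
and that $\|A\|_p,\|B\|_p<\infty$. There is a constant $C=C(p,b)$
such that
\begin{multline*}
  \log|\Det_p(1-A)|\leq\log|\Det_p(1-B)|\\
  +C\|A-B\|_p\big(\|A\|_p+\|B\|_p\big)^{p-1}.
\end{multline*}
\end{lemma}
\begin{proof}
Let $F:=(1-B)^{-1}(A-B)$, so that $1-A=(1-B)(1-F)$. For any operators
$B,F$ of finite rank,
\begin{equation} \label{e4}
  \Det_p\big((1-B)(1-F)\big)=\Det_p(1-B)\,\Det_p(1-F)\,e^{\Tr X},
\end{equation}
where $X:=\sum_{k<p}k^{-1}\big[(B+F-BF)^k-B^k-F^k\big]$. Every
monomial in $X$ contains the letter $F$. If $(B,F)$ is replaced by
$(\tau B,\tau F)$, the three determinants in \eqref{e4} are
$1+O(\tau^p)$. Hence the homogeneous parts of $X$ of degree less than
$p$ have trace zero, and we delete them. After this deletion,
\eqref{e4} extends by continuity to all $B,F$ with finite $p$-norm.

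In each remaining monomial we estimate one letter $F$ and $p-1$
further letters in $\|\cdot\|_p$, and the others in $\|\cdot\|$.
Since $\|F\|_p\leq b\|A-B\|_p$, H\"older's inequality gives the
required bound for $|\Tr X|$. The same upper bound for
$\log|\Det_p(1-F)|$ follows from \eqref{e3}.
\end{proof}

\begin{lemma} \label{t6}
Let $U_t$, $t\geq t_0>0$, be subharmonic in $\C$, locally uniformly
bounded above, and such that $U_t(-1)=0$. Let $U_0$ be harmonic
outside a closed set $\Gamma$, and assume that
\[
  \limsup_{t\to\infty}U_t(z)\leq U_0(z),\qquad z\notin\Gamma .
\]
Then every sequence $t\to\infty$ has a subsequence along which $U_t$
converges in $L^1_{\rm loc}$ to a subharmonic function $U$. Moreover,
$U=U_0$ on each component of $\C\setminus\Gamma$ which contains a
point $z$ such that $U_t(z)\to U_0(z)$.
\end{lemma}
\begin{proof}
By \cite[Theorem~4.1.9]{hor} such a subsequence exists, and along it
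$\limsup U_t\leq U$ everywhere, with equality almost everywhere. Thus
$U-U_0$ is subharmonic and non-positive on $\C\setminus\Gamma$. It
vanishes at any point where $U_t\to U_0$. The maximum principle gives
the conclusion.
\end{proof}

\section{Proof of Theorems~\ref{t1} and \ref{t2}}

We assume (H1) and (H2) throughout, and we fix an even integer
$p>d/2$. The letters $c,C$ denote positive constants independent of
$t$. Put
\[
  T:=-t^{-1}\Delta,\qquad \Lambda:=T+1,\qquad
  P_t(z):=\begin{pmatrix}T-zn&-m\\0&T-z\end{pmatrix},
\]
the latter with domain $H^2_0\oplus\CY$. If $J:=\diag(1,t)$, then
\begin{equation} \label{e5}
   P_t(z)=t^{-1}J^{-1}P(tz)J=M\big(t^{-1}J^{-1}LJ-z\big).
\end{equation}
We say that $z\in\C$ is \emph{regular} if $P_t(z)$ is invertible and
$\|P_t(z)^{-1}\|\leq C$ for all large $t$.

By (H1), the compact convex set $\CN$ can be separated from
$(-\infty,0]$. So there is $|\varphi|<\pi/2$ such that
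\begin{equation} \label{e6}
  \Re\big(e^{i\varphi}(\sigma+\nu)\big)\geq c\,(\sigma+1)
  \qquad\text{for all }\sigma\geq0,\ \nu\in\CN\cup\{1\}.
\end{equation}

\subsection{Two regular points}
Suppose first that $q:=1/m$ belongs to $L^\infty(D)$. We eliminate
$v$, as in the fourth order formulation of \cite{rysl}. The system
$P_t(z)(u,v)=(f,g)$ is equivalent to
\[
   v=q(T-z)u-\kappa zu-qf
\]
together with the variational equation
\[
   a(u,\phi)=\int_Dg\bar\phi+\int_Dqf\,(T-z)\bar\phi
   \qquad\text{for all }\phi\in H^2_0,
\]
where
\[
   a(u,\phi):=\int_D\big(q(T-z)u-\kappa zu\big)\,(T-z)\bar\phi .
\]
We give $H^2_0$ the norm $\|\Lambda u\|$, which dominates $\|u\|$ and
$\|Tu\|$. By the Lax--Milgram lemma, $z$ is regular provided that
\begin{equation} \label{e7}
   |a(u,u)|\geq c\|\Lambda u\|^2,\qquad u\in H^2_0 .
\end{equation}

\begin{lemma} \label{t7}
If $\kappa=1$ and $n$ is uniformly absorbing, then $z=1-i\eta$ is
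regular for all sufficiently small $\eta>0$.
\end{lemma}
\begin{proof}
Let $S:=T-1$, so that $T-z=S+i\eta$. Then
\[
  a(u,u)=\int_Dq\,(Su+i\eta u)(S\bar u+i\eta\bar u)
  -(1-i\eta)\big(\langle Su,u\rangle+i\eta\|u\|^2\big).
\]
The number $\langle Su,u\rangle$ is real, and $\Im q\leq-c$ by
\eqref{e2}. Hence
\begin{align*}
 -\Im a(u,u)&\geq c\|Su\|^2+\eta\|u\|^2\\
 &\qquad-(2\|q\|_\infty+1)\eta\|Su\|\,\|u\|
 -\|q\|_\infty\eta^2\|u\|^2\\
 &\geq\tfrac c2\|Su\|^2+(\eta-C\eta^2)\|u\|^2,
\end{align*}
with $c$ and $C$ independent of $\eta$. Since $\Lambda=S+2$, this
implies \eqref{e7} for each small $\eta$.
\end{proof}

The next lemma is a uniform version of the invertibility proved in
\cite{syl}, under our somewhat weaker hypotheses.

\begin{lemma} \label{t8}
The point $z=-1$ is regular.
\end{lemma}
\begin{proof}
If $D_0=\varnothing$, then
$a(u,u)=\int q|\Lambda u|^2+\kappa\langle\Lambda u,u\rangle$, and
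$0\leq\langle\Lambda u,u\rangle\leq\|\Lambda u\|^2$. So
$a(u,u)/\|\Lambda u\|^2$ lies in the sum of $[0,\kappa]$ and the
closed convex hull of the essential range of $q$. By (H2) this
compact set does not contain $0$, and \eqref{e7} follows.

In general, choose $\chi\in C_c^\infty(D)$ equal to $1$ near $D_0$.
The interior estimate
$t^{-1}\|\theta\nabla y\|^2\leq C(\|y\|^2+\|Ty\|^2)$, valid for
$\theta\in C_c^\infty(D)$, $y\in\CY$ and $t\geq1$, gives
\begin{equation} \label{e8}
  \|[T,\chi]y\|\leq Ct^{-1/2}\big(\|y\|+\|Ty\|\big).
\end{equation}
Let $P_t(-1)y=F$, where $y=(u,v)$. The equations imply that
$\|Ty\|\leq C(\|y\|+\|F\|)$.

Replace $m$ on $D_0$ by a constant from its essential range on
$D\setminus D_0$, and change $n=1+\kappa m$ accordingly. The first
paragraph applies to the new pencil. This pencil agrees with
$P_t(-1)$ on $(1-\chi)y$, so
\[
   \|(1-\chi)y\|\leq C\big(\|F\|+\|[T,\chi]y\|\big).
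\]
The same bound holds for $\chi y$. Indeed $\chi y\in H^2(\R^d)^2$
solves a triangular system on $\R^d$, where we set $n=1$ outside $D$,
and by \eqref{e6} both $T+n$ and $T+1$ have uniformly bounded
inverses on $L^2(\R^d)$. Adding the two bounds and using \eqref{e8},
we get $\|y\|\leq C\|F\|$ for large $t$. Thus $P_t(-1)$ is injective
and has closed range.

Suppose that $(f,g)\in\CH$ annihilates this range in the bilinear
pairing. Testing with $(u,0)$ gives $(T+n)f=0$ in $D$, so $f\in\CY$.
Testing with $(0,v)$ for all $v\in\CY$ gives $g\in H^2_0$ and
$\Lambda g=mf$. It follows that $P_t(-1)(g,f+\kappa g)=0$. Hence
$g=f=0$, and $P_t(-1)$ is onto.
\end{proof}

\subsection{Reduction to a compact operator}
From now on $t$ is large and $R:=P_t(-1)^{-1}$. Let $G$ be the
compression to $L^2(D)$ of the inverse of $\Lambda$ on $L^2(\R^d)$.
Then $G$ is compact, $0\leq G\leq1$, and
\[
   G\Lambda u=u\quad(u\in H^2_0),\qquad \Lambda Gg=g\ \text{ in }D
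   \quad(g\in L^2).
\]
Jensen's inequality, applied to an orthonormal basis of eigenvectors
of $G$, yields
\begin{equation} \label{e9}
  \|G\|_p^p\leq\Tr\big(1_D\Lambda^{-p}1_D\big)=c_p|D|\,t^{d/2},
  \qquad c_p:=\frac1{(2\pi)^d}\int_{\R^d}\frac{\mathrm{d}\xi}
  {(1+|\xi|^2)^p}.
\end{equation}

Put
\[
  X:=\diag(\Lambda,1)\,RM,\qquad \hat G:=\diag(G,1),\qquad
  A:=X\hat G .
\]
By Lemma~\ref{t8} and the first equation of the system, $\|X\|\leq
C$. Likewise, the map $Zf:=\diag(\Lambda,1)R(f,0)$ from $L^2$ to
$\CH$ satisfies $\|Z\|\leq C$. Since $P_t(-1)(0,Gg)=(-mGg,g)$, we
have
\begin{equation} \label{e10}
   A(f,g)=Z(nGf+mGg)+(0,Gg).
\end{equation}
So $A$ is the product of a uniformly bounded operator and
$G\oplus G$. In particular,
\begin{equation} \label{e11}
   \|A\|\leq C,\qquad \|A\|_p^p\leq Ct^{d/2}.
\end{equation}

On the other hand, $\hat GX=RM=tJ^{-1}(L+t)^{-1}J$ by \eqref{e5}. The
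operators $X\hat G$ and $\hat GX$ have the same non-zero spectrum,
with the same algebraic multiplicities. Therefore $L$ has discrete
spectrum, and the non-zero eigenvalues of $A$ are the numbers
$t/(\lambda+t)$, where $\lambda$ runs over the eigenvalues of $L$.
Those with $|\lambda|\leq t$ have modulus at least $1/2$, so
\eqref{e3} and \eqref{e11} give
\begin{equation} \label{e12}
    N(t)\leq Ct^{d/2}.
\end{equation}

Write $s:=z+1$. If $z$ is regular, the identities
\begin{gather*}
  (1-sRM)^{-1}=1+sP_t(z)^{-1}M,\\
  (1-sA)^{-1}=1+sX(1-sRM)^{-1}\hat G
\end{gather*}
show that $(1-sA)^{-1}$ is uniformly bounded for large $t$.

\subsection{Comparison with a model}
Let $\ell,\rho>0$. Consider the open cubes $Q$ of the grid
$\ell\Z^d$ which are contained in $D$, and let $D_\ell$ be their
union. Denote by $m_Q$ and $n_Q$ the averages of $m$ and $n$ over
$Q$, and note that $n_Q\in\CN$. Put
$\beta_Q^2:=|Q|^{-1}\int_Q|m-m_Q|^2$. Then
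\begin{equation} \label{e13}
  |D_\ell|\to|D|\quad\text{and}\quad\sum_Q|Q|\beta_Q^2\to0
  \qquad\text{as }\ell\to0 .
\end{equation}
The functions
\[
   e=|Q|^{-1/2}1_Q\,e^{i\xi\cdot x},\qquad
   \xi\in(2\pi/\ell)\Z^d,\quad \sigma:=|\xi|^2/t\leq\rho,
\]
are orthonormal. For each $Q$ there are
$(\omega+o(1))|Q|(\rho t)^{d/2}$ of them as $t\to\infty$. Let $\Pi$
be the orthogonal projection onto the span of all these functions,
and let $\hat\Pi:=\Pi\oplus\Pi$. We define $B$ to be zero on
$\ker\hat\Pi$, and to have the matrix
\begin{equation} \label{e14}
  \begin{pmatrix}n_Q/(\sigma+n_Q)&m_Q/(\sigma+n_Q)\\
  0&1/(\sigma+1)\end{pmatrix}
\end{equation}
in the basis $(e,0),(0,e)$ of each of the planes so obtained. By
\eqref{e6} its entries are at most $C/(1+\sigma)$ in modulus. So $B$
satisfies \eqref{e11} for large $t$, with $C$ independent of $\ell$
and $\rho$.

By the \emph{iterated limit} we mean that first $t\to\infty$, then
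$\ell\to0$ and finally $\rho\to\infty$, upper limits being taken when
necessary.

\begin{lemma} \label{t9}
In the iterated limit, $t^{-d/2}\|A-B\|_p^p\to0$.
\end{lemma}
\begin{proof}
Fix $\ell$ and $\rho$. Below, $o(1)$ refers to the norm as
$t\to\infty$ and is uniform in $e$. The constants in $O(\cdot)$ do
not depend on $\ell$ or $\rho$.

If $\chi\in C_c^\infty(Q)$ and $0\leq\chi\leq1$, then
$\chi e\in H^2_0$ and $(T-\sigma)\chi e=o(1)$. Moreover
$\|e-\chi e\|$ does not depend on $\xi$, and it can be made
arbitrarily small by the choice of $\chi$. For $\phi\in H^2_0$ we
have the exact identities
\[
   G\Lambda\phi=\phi,\qquad Z(T+n)\phi=(\Lambda\phi,0).
\]
We apply them to $\phi=\chi e$. Using \eqref{e6} and
$\|(n-n_Q)e\|\leq\beta_Q$, we obtain
\begin{equation} \label{e15}
   Ge=\frac{e}{\sigma+1}+o(1),\qquad
   Ze=\Big(\frac{\sigma+1}{\sigma+n_Q}\,e,\,0\Big)+O(\beta_Q)+o(1).
\end{equation}
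Substituting in \eqref{e10}, we see that $(A-B)(e,0)$ and
$(A-B)(0,e)$ are both $O(\beta_Q)+o(1)$. Since $\|A-B\|\leq C$ and
$p\geq2$, it follows that
\[
  \|(A-B)\hat\Pi\|_p^p\leq C\|(A-B)\hat\Pi\|_2^2
  \leq C(\rho t)^{d/2}\sum_Q|Q|\beta_Q^2+o(t^{d/2}).
\]
After division by $t^{d/2}$, this vanishes in the iterated limit by
\eqref{e13}.

By \eqref{e10}, the rest of $A-B$ satisfies
$\|A(1-\hat\Pi)\|_p\leq C\|G(1-\Pi)\|_p$. For non-negative operators
$Y_1,Y_2$ and $r\geq1$ we have
$\Tr Y_1^r+\Tr Y_2^r\leq\Tr(Y_1+Y_2)^r$. Taking $Y_1=G\Pi G$,
$Y_2=G(1-\Pi)G$ and $r=p/2$, we find that
\[
  \|G(1-\Pi)\|_p^p\leq\|G\|_p^p-\|G\Pi\|_p^p
  \leq c_p|D|\,t^{d/2}-\sum_e\langle Ge,e\rangle^p .
\]
By \eqref{e15}, as $t\to\infty$,
\[
  t^{-d/2}\sum_e\langle Ge,e\rangle^p\to
  \frac{|D_\ell|}{(2\pi)^d}\int_{|\xi|^2\leq\rho}
  \frac{\mathrm{d}\xi}{(1+|\xi|^2)^p}.
\]
The right side tends to $c_p|D|$ as $\ell\to0$ and $\rho\to\infty$.
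\end{proof}

Let $\mu_0$ be the sum of the images of the measure
$(2\pi)^{-d}\ud x\ud\xi$ on $D\times\R^d$ under the two maps
$(x,\xi)\mapsto|\xi|^2$ and $(x,\xi)\mapsto|\xi|^2/n(x)$. It is
supported in
\[
  \Gamma:=[0,\infty)\cup\Gamma_n,\qquad
  \Gamma_n:=\{re^{-i\alpha}:r\geq0,\
  \alpha_-\leq\alpha\leq\alpha_+\}.
\]
For $z<0$, scaling and analytic continuation in the value of $n$ give
\begin{equation} \label{e16}
   \int\frac{\mathrm{d}\mu_0(\zeta)}{(\zeta-z)^p}
   =c_pW(-z)^{d/2-p}.
\end{equation}
Define
\begin{align*}
  U_t(z)&:=t^{-d/2}\log\big|\Det_p\big(1-(z+1)A\big)\big|,\\
  U_0(z)&:=\int\log\Big|E_p\Big(\frac{z+1}{\zeta+1}\Big)\Big|
  \ud\mu_0(\zeta).
\end{align*}
These functions are subharmonic in $\C$ and vanish at $z=-1$. We have
$\Delta U_0=2\pi\mu_0$ and $\Delta U_t=2\pi\mu_t$, where $\mu_t$ is
$t^{-d/2}$ times the counting measure of the eigenvalues of $L/t$. By
\eqref{e3} and \eqref{e11}, $U_t(z)\leq C|z+1|^p$.

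\begin{lemma} \label{t10}
If $z\notin\Gamma$, then $\limsup_{t\to\infty}U_t(z)\leq U_0(z)$. If
in addition $z$ is regular, then $U_t(z)\to U_0(z)$. Furthermore,
\begin{equation} \label{e17}
  \sum_j(\lambda_j+t)^{-p}=c_pWt^{d/2-p}+o(t^{d/2-p}).
\end{equation}
\end{lemma}
\begin{proof}
Fix $z\notin\Gamma$ and put $s=z+1$. The blocks of $1-sB$ are
triangular, with diagonal entries
\[
  \frac{\sigma-zn_Q}{\sigma+n_Q}\qquad\text{and}\qquad
  \frac{\sigma-z}{\sigma+1}.
\]
These are bounded away from zero, uniformly in $\sigma\geq0$ and
$n_Q\in\CN$. Hence $\|(1-sB)^{-1}\|$ is bounded independently of
$t$, $\ell$ and $\rho$.

The function $\log|E_p(s\nu/(\sigma+\nu))|$ is continuous for
$\sigma\geq0$ and $\nu\in\CN\cup\{1\}$, and it is
$O((1+\sigma)^{-p})$. By \eqref{e14},
$t^{-d/2}\log|\Det_p(1-sB)|$ is a Riemann sum in the variable
$\xi/\sqrt t$. By \eqref{e13} and dominated convergence, it tends to
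$U_0(z)$ in the iterated limit. Lemmas~\ref{t5} and \ref{t9} now give
the first claim. If $z$ is regular, then $(1-sA)^{-1}$ is uniformly
bounded too, so we may interchange $A$ and $B$ in Lemma~\ref{t5}.
This gives the second claim.

In the same way, $t^{-d/2}\Tr B^p$ tends to the integral \eqref{e16}
at $z=-1$. Also
$|\Tr A^p-\Tr B^p|\leq p\|A-B\|_p(\|A\|_p+\|B\|_p)^{p-1}$. So
\eqref{e17} follows from Lemma~\ref{t9} and Lidskii's theorem. The
eigenvalue $0$ of $L$, if present, contributes only $O(t^{-p})$.
\end{proof}

Lemma~\ref{t6} is now applicable. Every sequence $t\to\infty$ has a
subsequence along which $U_t\to U$ in $L^1_{\rm loc}$. Along it,
$\mu_t\to\mu:=\Delta U/2\pi$ vaguely, and
\begin{equation} \label{e18}
 \begin{gathered}
  U=U_0\ \text{ on every component of }\C\setminus\Gamma\\
  \text{which contains a regular point.}
 \end{gathered}
\end{equation}

\subsection{Proof of Theorem~\ref{t1}}
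In this case $\C\setminus\Gamma$ has two components. One contains
$-1$. The other is the sector $-\alpha_-<\arg z<0$, which contains
$1-i\eta$ for small $\eta>0$. By Lemmas~\ref{t7} and \ref{t8} and by
\eqref{e18}, $U=U_0$ on both. The positive axis has area zero, so
$U=U_0$ almost everywhere on the open set $\C\setminus\Gamma_n$.
Hence $\mu=\mu_0$ on this set. The limit does not depend on the
subsequence, so $\mu_t\to\mu_0$ vaguely on $\C\setminus\Gamma_n$ as
$t\to\infty$.

On $\C\setminus\Gamma_n$ the measure $\mu_0$ is carried by the
positive axis, and $\mu_0((0,x])=\omega|D|x^{d/2}$. No mass is lost
at the origin, because \eqref{e12} gives
\[
   \limsup_{t\to\infty}\mu_t(\{|z|\leq\delta\})\leq C\delta^{d/2}.
\]
Evaluating $\mu_t$ on $\{\delta<|z|\leq1,\ |\arg z|<\varepsilon\}$
and letting $\delta\to0$, we obtain a). The part of the annulus
$\delta\leq|z|\leq1$ which lies outside the two sectors in a) and b)
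is a compact subset of $\C\setminus\Gamma$. Its $\mu_t$-measure
therefore tends to zero, and this proves b).

If $\arg n$ is constant, then $\Gamma$ itself has area zero. Thus
$\mu_t\to\mu_0$ vaguely on all of $\C$. The unit circle is
$\mu_0$-null, and the unit disc has $\mu_0$-measure
$\omega\int_D(1+|n|^{d/2})$. This proves c).

\subsection{Proof of Theorem~\ref{t2}}
Discreteness and the upper bound were established with \eqref{e12}.

Suppose that the lower limit in a) is zero. Choose a sequence along
which it is attained and $U_t\to U$. Then $\mu$ vanishes on the
annulus $1<|z|<1+\eta$. So $U$ is harmonic there, and
$\Phi:=2\partial_zU$ is holomorphic and single-valued in this
annulus. By Lemma~\ref{t8} and \eqref{e18}, $U=U_0$ near the negative
axis. We differentiate $U_0$ under the integral sign and use
\eqref{e16}, to get
\[
  \Phi^{(p-1)}(z)=-(p-1)!\,c_pW(-z)^{d/2-p},\qquad -1-\eta<z<-1 .
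\]
Let $W\neq0$. If $d$ is odd, the right side has no single-valued
continuation around the annulus. If $d$ is even, its exponent is an
integer between $1-p$ and $-1$. No such power occurs in the
$(p-1)$-th derivative of a Laurent series. In both cases we have a
contradiction, and a) is proved.

For b), observe that $\|A\|\leq C$ implies
$|\lambda_j+\tau|\geq\tau/C$ for all $j$ and all large $\tau$. So,
after discarding finitely many eigenvalues, we may assume that
$|\lambda_j|\geq1$ and $|\arg\lambda_j|\leq\pi-c$. This affects
neither b) nor \eqref{e17}, and it ensures that
$|\lambda_j+\tau|\geq c(|\lambda_j|+\tau)$ for all $\tau>0$. Put
\[
  I_j(t):=\int_0^t\frac{\tau^{p-d/2-1}}{(\lambda_j+\tau)^p}\ud\tau .
\]
By \eqref{e17}, $\sum_jI_j(t)=c_pW\log t+o(\log t)$. Moreover
$I_j(\infty)=b_p\lambda_j^{-d/2}$, where
$b_p:=\Gamma(d/2)\Gamma(p-d/2)/\Gamma(p)$ is Euler's beta integral.
We have
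\begin{align*}
  |I_j(t)-I_j(\infty)|&\leq Ct^{-d/2}&&\text{if }|\lambda_j|\leq t,\\
  |I_j(t)|&\leq Ct^{p-d/2}|\lambda_j|^{-p}&&\text{if }|\lambda_j|>t .
\end{align*}
By \eqref{e12}, these bounds sum to $O(1)$. Hence
\[
  b_p\sum_{|\lambda_j|\leq t}\lambda_j^{-d/2}=c_pW\log t+o(\log t).
\]
Since $c_p=\frac d2\omega b_p$, this is b).

Finally, if $\kappa=0$, then $\Gamma=[0,\infty)$. Its complement is
connected and contains the regular point $-1$. By \eqref{e18},
$\mu_t\to\mu_0$ vaguely on $\C$, and the unit disc has
$\mu_0$-measure $2\omega|D|$. This proves c).

\section{The exceptional media}

Theorems~\ref{t1} and \ref{t2} give infinitely many eigenvalues under
(H1) and (H2), unless $W=0$ and the medium is not uniformly
absorbing. We have not settled this remaining case. Within
Sylvester's class it can occur only if $d\geq5$, or if $d\in\{3,4\}$
and the medium has gain, that is, $\Im n<0$ on a set of positive
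measure.

The proof shows where the difficulty lies. When $W=0$, identity
\eqref{e16} implies that $U_0$ is the real part of a polynomial on
the component of $\C\setminus\Gamma$ which contains $-1$. The
information available on that component is then compatible with an
empty spectrum. For uniformly absorbing media this is overcome by
Lemma~\ref{t7}, which provides a regular point on the other side of
the positive axis. We do not know whether a medium satisfying (H1)
and (H2) can have no transmission eigenvalues at all. Nor do we
address the completeness of the generalized eigenfunctions, which is
also raised in \cite{syl}.

\end{document}
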